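# The exact defect and the topological geometry of the braid-to-concordance quasihomomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brandenbursky and Kędra showed that closing braids gives a quasihomomorphism $\Psi_n$ from the braid group $B_n$ to the knot concordance group, with defect at most $3n+1$. We prove that the defect is exactly $n-1$. We then compute all topological four-genus distances in the image of $\Psi_n$, up to an additive error $5n-3$, in terms of signatures. The main step bounds the topological four-genus of any knot by its maximal signature and the number of generators of its Alexander module. As applications, we classify the quasimorphisms on $B_n$ controlled by the topological four-genus, and we determine that genus for every torus knot to within $3$.

## 1. Introduction

Let $\mathcal C$ be the smooth concordance group. The smooth and locally flat four-genera $g_4\ge g_{\rm top}$ are pseudonorms on $\mathcal C$. Let $\operatorname{sig}_K\colon S^1\to\mathbb Z$ be the Levine–Tristram signature of a knot $K$, averaged at its jumps. Put $\hat\sigma(K)=\|\operatorname{sig}_K\|_\infty$. This is an even integer, and
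$$\hat\sigma(K)\le 2g_{\rm top}(K) \tag{1}$$
(see [Po]).

We recall the map of [BK]. For $\alpha\in B_n$, let $M(\alpha)$ be the set of $i\ge1$ such that $i+1$ is the least element of a cycle of the permutation of $\alpha$. For $M\subset\{1,\dots,n-1\}$, let $\sigma_M$ be the product of the Artin generators $\sigma_i$, $i\in M$, in increasing order. The closure $K_\alpha$ of $\alpha\sigma_{M(\alpha)}$ is a knot, and $\Psi_n(\alpha)=[K_\alpha]\in\mathcal C$. These maps are compatible with the inclusions $B_n\subset B_{n+1}$. The *defect* of $\Psi_n$ is
$$D(\Psi_n)=\sup_{\alpha,\beta\in B_n} g_4\big(\Psi_n(\alpha\beta)-\Psi_n(\alpha)-\Psi_n(\beta)\big).$$

### Previous results

The main theorem of [BK], building on [Br], is $D(\Psi_n)\le 3n+1$. Better constants are known for real-valued homogenizations [FH, Fe]. In particular, a homogeneous quasimorphism satisfying $|f(\beta)|\le Ag_4(\hat\beta)+C$ has defect at most $A(n-1)/2$ [Fe, Proposition 5]. The standard cobordism used in such arguments gives $D(\Psi_n)\le 2(n-1)$ when applied directly.

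Inequality (1) is known to be sharp, or nearly so, for special families of braids.

- Baader, Banfield and Lewark [BBL] proved equality for 3-strand torus knots, and a genus error of at most one for 4- and 6-strand torus knots.
- They also bounded the asymptotic ratio $g_{\rm top}/g_4$ of torus knots by $14/27$. This improved the bounds $3/4$ of [BFLL] and $2/3$ of McCoy.
- Equality holds for further families of 3-braids [BLMT], but Yanagida [Y] found positive 3-braid knots for which it fails by one.

On the algebraic side, Livingston [Li] determined the minimal rank of a Hermitian Witt class over $\mathbb Q(t)$ modulo torsion. He used this rank as a lower bound for the four-genus.

### New results

**Theorem A.** *For every $n\ge2$ we have $D(\Psi_n)=n-1$. The same holds if $g_4$ is replaced by $g_{\rm top}$, or by the stabilization of either genus.*

Define the homogenized signature, which goes back to Gambaudo and Ghys [GG], by
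$$\Sigma_\alpha(\omega)=\lim_{k\to\infty}\tfrac1k\operatorname{sig}_{K_{\alpha^k}}(\omega).$$
It is a continuous function of $\omega\in S^1$ (see §5). The next theorem shows that it determines the whole coarse geometry of $\Psi_n$ in the topological category.

**Theorem B.** *For all $n\ge2$ and all $\alpha,\beta\in B_n$,*
$$\Big|\,g_{\rm top}\big(\Psi_n(\alpha)-\Psi_n(\beta)\big)-\tfrac12\|\Sigma_\alpha-\Sigma_\beta\|_\infty\Big|\le 5n-3 .$$
*In particular, $\lim_{k}g_{\rm top}(\Psi_n(\alpha^k))/k=\frac12\|\Sigma_\alpha\|_\infty$.*

An error linear in $n$ is unavoidable (§5). Theorem B follows from Theorem A and the following converse to (1).

**Theorem C.** *Let $K$ be a knot whose integral Alexander module can be generated by $m$ elements. Assume $m\ge2$ or $\hat\sigma(K)>0$. Then*
$$\tfrac12\hat\sigma(K)\le g_{\rm top}(K)\le \tfrac12\hat\sigma(K)+\lfloor 3m/2\rfloor+2 .$$

The number $m$ need not be minimal, so the theorem applies to every knot.

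One use of $\Psi_n$ in [BK] is to produce quasimorphisms controlled by the four-genus. In the topological category we can now list all of them.

**Corollary D.** *Let $f$ be a homogeneous quasimorphism on $B_n$ and let $A\ge0$. The following are equivalent.*

1. *There is a constant $C$ such that $|f(\beta)|\le A\,g_{\rm top}(\hat\beta)+C$ whenever the closure $\hat\beta$ is a knot.*
2. *There is a signed Borel measure $\mu$ on $S^1$, of total variation at most $A/2$, such that $f(\beta)=\int\Sigma_\beta\,d\mu$ for all $\beta$.*

Brandenbursky and Kędra bound the stable four-genus above in terms of stable commutator length. For $g_{\rm top}$ there is no reverse bound.

**Corollary E.** *Let $n\ge 3$ and $\gamma=\sigma_1\sigma_2^{-2}\sigma_1^{3}\sigma_2^{-1}\sigma_1^{2}\sigma_2^{-3}\in[B_n,B_n]$. Then $\operatorname{scl}_{B_n}(\gamma)>0$, but $g_{\rm top}(\Psi_n(\gamma^k))\le7$ for all $k$. Some homogeneous quasimorphism on $B_n$ violates condition 1 of Corollary D for every $A$.*

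This answers the locally flat version of a question of Feller [Fe, §2]. We do not settle his smooth question.

**Corollary F.** *Every torus knot satisfies $0\le g_{\rm top}(T_{p,q})-\frac12\hat\sigma(T_{p,q})\le3$. Consequently*
$$\lim_{p,q\to\infty}\frac{g_{\rm top}(T_{p,q})}{g_4(T_{p,q})}=\frac12 .$$

The proof of Theorem A is elementary. Theorem C uses two deep published results, both stated below: Feller and Lewark's consequence of Freedman's theorem, and a theorem of Suresh on Galois cohomology.

## 2. The exact defect

We use two standard cobordisms (compare [Br, BK, FH]).

**(a)** Inserting or deleting a letter in a braid word changes the closure by one oriented saddle move.

**(b)** If $\gamma_1,\gamma_2\in B_n$ close to knots, then $n-1$ saddle moves turn $\hat\gamma_1\#\hat\gamma_2$ into $\widehat{\gamma_1\gamma_2}$.

To see (b), draw the two closed braids side by side, both running anticlockwise, with their trivial parts facing each other. Join corresponding strands by $n$ saddles, starting with the outermost pair. The result is $\widehat{\gamma_1\gamma_2}$, and the first saddle alone produces the connected sum.

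### Upper bound

Let $a,b$ be the permutations of $\alpha,\beta$, and let $c(\cdot)$ count cycles. Let $\kappa$ be the number of orbits of the group $\langle a,b\rangle$. Consider the $n$-sheeted cover of $S^2$ branched over three points with monodromies $a$, $b$, $(ab)^{-1}$. It is a closed orientable surface with $\kappa$ components. Computing its Euler characteristic gives
$$c(a)+c(b)+c(ab)-n\le2\kappa. \tag{2}$$

Let $O$ be the set of $i\ge1$ such that $i+1$ is the least element of an orbit of $\langle a,b\rangle$. Such an element is also least in its cycle under each of $a$, $b$ and $ab$. Hence
$$O\subset M(\alpha)\cap M(\beta)\cap M(\alpha\beta),\qquad |O|=\kappa-1 .$$

The knot $K_\alpha$ is also the closure of $\sigma_{M(\alpha)}\alpha$. By (b), $n-1$ saddles turn $K_\alpha\#K_\beta$ into the closure of $\sigma_{M(\alpha)}\alpha\beta\sigma_{M(\beta)}$. This braid is conjugate to $\alpha\beta\,\sigma_{M(\beta)}\sigma_{M(\alpha)}$.

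Now delete all of $\sigma_{M(\beta)}$. Delete letters from $\sigma_{M(\alpha)}$ to reach $\sigma_O$, and then insert letters to reach $\sigma_{M(\alpha\beta)}$. The resulting closure is $K_{\alpha\beta}$. By (2), the number of insertions and deletions is
$$|M(\alpha)|+|M(\beta)|+|M(\alpha\beta)|-2|O|=c(a)+c(b)+c(ab)-2\kappa-1\le n-1 .$$

So at most $2(n-1)$ saddles join the knots $K_\alpha\#K_\beta$ and $K_{\alpha\beta}$. The cobordism has no births or deaths, so it is connected, and its genus is at most $n-1$. Thus $D(\Psi_n)\le n-1$.

### Lower bound

Put $\delta_n=\sigma_1\cdots\sigma_{n-1}$ and $\delta_n'=\sigma_{n-1}\cdots\sigma_1$. Both close to the unknot, so $\Psi_n$ vanishes on both. Their product is pure. Hence $K_{\delta_n\delta_n'}$ is the closure of $\delta_n\delta'_n\delta_n$, which is conjugate to $\delta_n^2\delta_n'$.

The relations $\delta_n\sigma_i=\sigma_{i+1}\delta_n$ for $i\le n-2$ give $\delta_n^2=\sigma_1\delta_n\delta_{n-1}$. Using this twice, we obtain for $n\ge3$
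$$\sigma_1^j\,\delta_n^2\delta_n'=\sigma_1^{j+1}\delta_n^2\delta'_{n-1}=\sigma_1^{j+2}\,\delta_{n-1}\sigma_{n-1}\delta_{n-1}\delta'_{n-1}.$$
The last braid destabilizes to $\sigma_1^{j+2}\delta_{n-1}^2\delta'_{n-1}\in B_{n-1}$. Starting from $j=0$ and iterating, we reach $\sigma_1^{2n-1}\in B_2$. Therefore
$$\Psi_n(\delta_n\delta_n')-\Psi_n(\delta_n)-\Psi_n(\delta_n')=[T_{2,2n-1}].$$
This knot has $\hat\sigma=2(n-1)$. By (1) and additivity of the signature, each of the four genera in Theorem A is at least $n-1$ on it. All four are bounded above by $g_4$, so Theorem A follows. ∎

## 3. From Witt rank to genus

Let $\Lambda=\mathbb Z[t^{\pm1}]$ and $E=\mathbb Q(t)$, with the involution $\bar t=t^{-1}$. We write $X^*$ for the conjugate transpose of a matrix $X$. Let $V$ be a $2g\times2g$ Seifert matrix of $K$, and put
$$W=(1-t)V+(1-t^{-1})V^T=(t^{-1}-1)(tV-V^T).$$
This is a nonsingular Hermitian form over $E$. Let $\rho(K)$ be the rank of its anisotropic part, that is, the least rank in its Witt class.

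**Proposition 3.1.** *If the Alexander module of $K$ is generated by $m$ elements, then $g_{\rm top}(K)\le\frac12\rho(K)+m$.*

We need two lemmas. The first is a Hermitian version of Amer's theorem on pairs of quadratic forms. Its proof adapts the Cassels–Pfister reflection argument (see [EKM, §17]).

**Lemma 3.2.** *If $W$ vanishes identically on an $\ell$-dimensional subspace of $E^{2g}$, then the bilinear form $V$ vanishes identically on an $\ell$-dimensional subspace of $\mathbb Q^{2g}$.*

*Proof.* Put $S=V+V^T$, $J=V-V^T$ and $z=(t+1)/(t-1)$. Then $E=\mathbb Q(z)$, $\bar z=-z$, and
$$W=\tfrac12(2-t-t^{-1})(S+zJ).$$
So we may work with the form $h(u,u')=u^*(S+zJ)u'$.

Consider all $E$-linearly independent families $u_1,\dots,u_\ell\in\mathbb Q[z]^{2g}$ on whose span $h$ vanishes. Choose one minimizing $\sum d_i$, where $d_i=\deg u_i$. Let $v_i\in\mathbb Q^{2g}$ be the leading coefficient of $u_i$, and let $U$ be the span of the $v_i$. The coefficient of $z^{d_i+d_j+1}$ in $h(u_i,u_j)=0$ shows that $J$ vanishes on $U$.

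Let $v=\sum c_iv_i$, where the $c_i\in\mathbb Q$ are not all zero. Among the indices with $c_j\neq0$, choose $j$ with $d=d_j$ maximal. Set
$$u=\sum_{c_i\ne0}c_iz^{d-d_i}u_i=vz^d+wz^{d-1}+\cdots,$$
with $w=0$ if $d=0$. Replacing $u_j$ by $u$ does not change the span, so minimality forces $v\ne0$. Hence $\dim U=\ell$.

Suppose that $a=v^TSv\neq0$. Since $h(v,v)=a$, the reflection
$$R(y)=y-2a^{-1}h(v,y)\,v$$
is an isometry of $h$. It preserves $\mathbb Q[z]^{2g}$. As $J$ vanishes on $U$, we have $\deg R(u_i)\le d_i$ and $\deg R(u)\le d$.

The coefficient of $z^{2d}$ in $h(u,u)=0$ gives $a+2v^TJw=0$. Thus the coefficient of $z^d$ in $h(v,u)$ is $a+v^TJw=a/2$. It follows that $\deg R(u)<d$. The family consisting of $R(u)$ and the $R(u_i)$ with $i\neq j$ now contradicts minimality.

So $v^TSv=0$ for all $v\in U$. By polarization $S$ vanishes on $U$, and therefore so does $V=(S+J)/2$. ∎

**Lemma 3.3.** *Let $A$ be a Hermitian $N\times N$ matrix over $\Lambda$ whose upper left $\ell\times\ell$ block is zero. Suppose that $\operatorname{coker}A$ is generated by $m$ elements. Then there is a congruence over $\Lambda$*
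$$A\oplus\begin{pmatrix}0&I_m\\ I_m&0\end{pmatrix}\cong A'\oplus\begin{pmatrix}0&I_\ell\\ I_\ell&Q\end{pmatrix}$$
*with $A'$ and $Q$ Hermitian, and $A'$ of size $N+2m-2\ell$.*

*Proof.* Call the left side $\tilde A$, and let $A_0$ consist of the first $\ell$ rows of $A$. The module $\operatorname{coker}A_0$ is a quotient of $\operatorname{coker}A$. So there is an $\ell\times m$ matrix $Z$ such that $(A_0\mid Z)\colon\Lambda^{N+m}\to\Lambda^\ell$ is onto.

Define $X$ by $X^*=(\,I_\ell\ \ 0\mid Z\mid 0\,)$, where the three blocks have widths $N,m,m$. Then
$$X^*\tilde A=(A_0\mid0\mid Z),\qquad X^*\tilde AX=0 .$$
The first of these matrices is onto, so there is a matrix $Y$ with $X^*\tilde AY=I_\ell$.

The columns of $X$ and $Y$ have Gram matrix $\left(\begin{smallmatrix}0&I\\ I&Q\end{smallmatrix}\right)$, where $Q=Y^*\tilde AY$. This matrix is invertible over $\Lambda$. Hence these columns form a basis of an orthogonal direct summand. The orthogonal complement is a finitely generated projective $\Lambda$-module, so it is free [Sw]. Let $A'$ be its Gram matrix. ∎

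We also use the following result.

> **Theorem (Feller–Lewark [FL, Theorem 1.1]).** Suppose the Blanchfield pairing of $K$ is presented by a Hermitian matrix $A(t)$ of size $2r$ over $\Lambda$, and $A(1)$ has signature zero. Then $K$ bounds a locally flat oriented surface of genus $r$ in $B^4$ whose complement has fundamental group $\mathbb Z$.

*Proof of Proposition 3.1.* Put $\ell=g-\rho(K)/2$. The form $W$ vanishes on a subspace of dimension $\ell$. By Lemma 3.2, $V$ vanishes on a direct summand of $\mathbb Z^{2g}$ of rank $\ell$.

This summand is isotropic for the unimodular skew form $V-V^T$, so a basis of it extends to a symplectic basis. In that basis
$$V=\begin{pmatrix}B&C+I\\ C^T&D\end{pmatrix},$$
where $B,D$ are symmetric $g\times g$ matrices and the upper left $\ell\times\ell$ block of $B$ is zero.

By [BF, §2], following Ko, the Blanchfield pairing is presented by
$$A(t)=\begin{pmatrix}B&(1-t)C-tI\\ (1-t^{-1})C^T-t^{-1}I&(2-t-t^{-1})D\end{pmatrix}.$$
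Other conventions negate or transpose this matrix, which does not affect the argument. The cokernel of $A$ is the Alexander module, and $A(1)=\left(\begin{smallmatrix}B&-I\\-I&0\end{smallmatrix}\right)$ has signature zero.

Apply Lemma 3.3. The two auxiliary summands there are invertible over $\Lambda$ and have signature zero at $t=1$. So $A'$ presents the same pairing as $A$, and $A'(1)$ has signature zero. The size of $A'$ is $2g+2m-2\ell=\rho(K)+2m$. The Feller–Lewark theorem completes the proof. ∎

## 4. Bounding the Witt rank

Let $K$ and $m$ be as in Theorem C, and put
$$k=\hat\sigma(K)+2\lfloor m/2\rfloor .$$
This number is even, and $k\ge2$ by hypothesis.

**Proposition 4.1.** $\rho(K)\le k+4$.

Together with Proposition 3.1, this gives
$$g_{\rm top}(K)\le\tfrac12\hat\sigma(K)+\lfloor m/2\rfloor+2+m,$$
which is Theorem C. To prove the proposition, we build a form of rank $k$ with the same signatures as $W$, and then bound the rank of the difference.

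Let $x=t+t^{-1}$. The fixed field of the involution is $F=\mathbb Q(x)$, and $E=F(\sqrt\theta)$ with $\theta=x^2-4$. Every nonsingular Hermitian form over $E$ has a diagonalization $\langle a_1,\dots,a_N\rangle$ with $a_i\in F^\times$. Its *signature function* is
$$\xi\longmapsto\sum_i\operatorname{sgn}a_i(\xi),\qquad \xi\in(-2,2).$$
We consider this function up to finitely many points, and it is then independent of the diagonalization. For $W$, it sends $\omega+\bar\omega$ to $\operatorname{sig}_K(\omega)$.

The next lemma is in the spirit of [Li].

**Lemma 4.2.** *There is a nonsingular form $h_0=\langle f_1,\dots,f_k\rangle$ with the same signature function as $W$.*

*Proof.* Let $\xi_1<\dots<\xi_r$ be the numbers $\omega+\bar\omega$, where $\omega\in S^1$ is a root of the Alexander polynomial. They lie in $(-2,2)$, and the signature function of $W$ is locally constant away from them. If $r=0$, this function vanishes and we take $h_0$ hyperbolic. Assume $r>0$.

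Let $p\in\mathbb Q[x]$ be the minimal polynomial of some $\xi_j=\omega+\bar\omega$. Since $\omega$ is not real, $[\mathbb Q(\omega):\mathbb Q(\xi_j)]=2$. Hence $p(t+t^{-1})$ is prime in $\mathbb Q[t^{\pm1}]$. The localization at this prime is a discrete valuation ring whose uniformizer $p$ is fixed by the involution.

The form $W$ can be diagonalized over this ring. Indeed, after dividing by the largest possible power of $p$, it has nonzero reduction modulo $p$. The residue field has characteristic zero, so some vector has unit length. Split it off and repeat.

The diagonal entries have the form $p^{e_i}u_i$, where the $u_i\in F$ are units of the local ring. The cokernel of $W$ over this ring is the localized Alexander module, so at most $m$ of the $e_i$ are positive. Let $n_p\le m$ be the number of odd $e_i$.

At every root $\xi_j$ of $p$, exactly $n_p$ diagonal entries change sign. The total rank $2g$ is even. So the signatures just to the left and right of $\xi_j$ are $b_j-c_j$ and $b_j+c_j$, where
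$$|c_j|\le n_p\le m,\qquad b_j\equiv c_j\equiv n_p\pmod 2. \tag{3}$$
We have $|b_j|+|c_j|\le\hat\sigma(K)$. Also $n_p-|c_j|$ is even and at most $m$. Hence $|b_j|+n_p\le k$. We can therefore choose $\varepsilon^{(j)}\in\{\pm1\}^k$ whose first $n_p$ entries sum to $c_j$ and whose remaining entries sum to $b_j$.

For $1\le i\le k$, let $P_i$ be the product of those distinct polynomials $p$ above for which $n_p\ge i$. All roots of $P_i$ in $(-2,2)$ are among the $\xi_j$. Choose rational numbers $y_j\in(\xi_j,\xi_{j+1})$ for $1\le j<r$. They cut $(-2,2)$ into open intervals $I_j\ni\xi_j$.

Multiply $P_i$ by a sign and by a suitable subset of the factors $x-y_j$. We obtain a polynomial $f_i$ that has sign $\varepsilon^{(j)}_i$ just to the right of $\xi_j$, for every $j$. Within $I_j$, the polynomial $f_i$ can change sign only at $\xi_j$. It does so exactly when $i\le n_p$, where $p$ is the minimal polynomial of $\xi_j$. Thus on $I_j$ the form $\langle f_1,\dots,f_k\rangle$ has signature $b_j-c_j$ to the left of $\xi_j$ and $b_j+c_j$ to the right. ∎

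For the remainder we use the following facts. Here $I^jL$ denotes the $j$-th power of the fundamental ideal in the Witt ring of a field $L$.

- **(Q1) Jacobson** [Sch, Ch. 10, §1]. The trace form of $h=\langle a_1,\dots,a_N\rangle$ is the quadratic form $q_h=\langle1,-\theta\rangle\otimes\langle a_1,\dots,a_N\rangle$ over $F$. It is isotropic exactly when $h$ is. Hence $h\mapsto q_h$ is injective on Witt classes and doubles the anisotropic dimension.

- **(Q2) Pfister** [EKM, §31]. A form over $F$ with signature zero at every ordering is torsion in the Witt ring.

- **(Q3) Milnor** [Mi, §5]. For a number field $L$ there is an exact sequence
$$0\to I^4L\to I^4L(x)\to\bigoplus_p I^3(L[x]/p)\to0,$$
where $p$ runs over the monic irreducible polynomials. By Hasse–Minkowski, $I^3$ of a number field is torsion-free, and it is zero for a totally imaginary field. Hence $I^4F$ is torsion-free, and $I^4F'=0$ for $F'=\mathbb Q(\sqrt{-1})(x)$.

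- **(Q4) Transfer** [EKM, §40]. Let $\lambda\colon F'\to F$ be a nonzero $F$-linear map with $\lambda(1)=0$, and let $\lambda_*$ be the Scharlau transfer. Then the following sequence is exact:
$$I^3F'\xrightarrow{\ \lambda_*\ }I^3F\xrightarrow{\ \otimes\langle1,1\rangle\ }I^4F .$$

- **(Q5) Suresh** [Su]. If $L$ is the function field of a curve over a totally imaginary number field, then every element of $H^3(L,\mathbb Z/2)$ is a symbol.

The Merkurjev–Suslin–Rost isomorphism $I^3/I^4\cong H^3(-,\mathbb Z/2)$ takes 3-fold Pfister forms to symbols [EKM, §16]. Since $I^4F'=0$, (Q5) shows that every element of $I^3F'$ is the class of a 3-fold Pfister form.

**Lemma 4.3.** *Let $w=\langle a_1,\dots,a_{2N}\rangle$ be a nonsingular Hermitian form over $E$ with zero signature function. Suppose that $(-1)^N\prod a_i$ is a square in $F$. Then the anisotropic part $w_{\rm an}$ has rank at most $6$. If $w_{\rm an}\neq0$, it represents every element of $F^\times$.*

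*Proof.* By the discriminant hypothesis, the quadratic form $\langle a_1,\dots,a_{2N}\rangle$ lies in $I^2F$. So $q_w\in I^3F$.

Fix an ordering of $F$. In the real closure, $x$ lies in one of the intervals cut out by the real zeros and poles of $\theta,a_1,\dots,a_{2N}$. So the signs of these elements in the ordering agree with their signs on a real interval. If that interval lies in $(-2,2)$, then $\langle a_1,\dots,a_{2N}\rangle$ has signature zero. Otherwise $\langle1,-\theta\rangle$ has signature zero.

By (Q2), $q_w$ is therefore torsion. By (Q3),
$$\langle1,-a\rangle\otimes q_w=0\quad\text{in the Witt ring, for all }a\in F^\times. \tag{4}$$

Take $a=-1$. By (Q4) and (Q5), $q_w$ is Witt equivalent to $\lambda_*\pi$ for a 3-fold Pfister form $\pi$ over $F'$. Write $\pi=\langle1\rangle\perp\pi'$ with $\dim\pi'=7$. The form $\lambda_*\langle1\rangle$ is hyperbolic because $\lambda(1)=0$. So $q_w$ has anisotropic dimension at most $14$. By (Q1), $w_{\rm an}$ has rank at most $7$. This rank is even, so it is at most $6$.

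Finally, (4) and (Q1) give $a\,w_{\rm an}\cong w_{\rm an}$ for every $a\in F^\times$. This proves the last assertion. ∎

*Proof of Proposition 4.1.* Write $W\cong\langle a_1,\dots,a_{2g}\rangle$ and take $h_0$ from Lemma 4.2. The form $W\perp(-h_0)$ has zero signature function. So its signed discriminant
$$d=(-1)^{g+k/2}\prod_i a_i\prod_i(-f_i)$$
is positive on $(-2,2)$, away from finitely many points.

Replace $f_1$ by $df_1$. This preserves the signature function and makes the signed discriminant a square. Lemma 4.3 now applies to $w=W\perp(-h_0)$.

The form $W$ is Witt equivalent to $h_0\perp w_{\rm an}$. If $w_{\rm an}=0$, then $\rho(K)\le k$. Otherwise $w_{\rm an}$ represents $-f_1$. Then $h_0\perp w_{\rm an}$ is isotropic, so $\rho(K)\le k+6-2$. ∎

This completes the proof of Theorem C.

## 5. Theorem B and the corollaries

If a knot group has $r$ generators, then its Alexander module has $r-1$ generators. Indeed, Nielsen moves put all but one of the generators in the commutator subgroup, which those generators then normally generate. So we may take $m=n-1$ for a closed $n$-braid and $m=1$ for a torus knot.

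By Theorem A and (1), each map $\alpha\mapsto\operatorname{sig}_{K_\alpha}(\omega)$ is a quasimorphism of defect at most $2(n-1)$. A quasimorphism differs from its homogenization by at most its defect. Hence
$$\|\operatorname{sig}_{K_\alpha}-\Sigma_\alpha\|_\infty\le2(n-1). \tag{5}$$
The map $\alpha\mapsto\Sigma_\alpha$ is thus homogeneous, conjugation invariant, and additive up to an error bounded in the supremum norm.

Applying (5) to $\alpha^k$ shows that $\frac1k\operatorname{sig}_{K_{\alpha^k}}$ converges uniformly to $\Sigma_\alpha$. By (3), the jumps of these step functions are $O(n/k)$. So $\Sigma_\alpha$ is continuous.

**Proof of Theorem B.** Let $K=K_\alpha\#(-K_\beta)$, where the minus sign denotes the reversed mirror image. Theorem C with $m=2(n-1)$ gives
$$0\le g_{\rm top}(K)-\tfrac12\hat\sigma(K)\le3(n-1)+2 .$$
By (5), the numbers $\frac12\hat\sigma(K)$ and $\frac12\|\Sigma_\alpha-\Sigma_\beta\|_\infty$ differ by at most $2(n-1)$. The total error is at most $5n-3$. The limit formula follows by applying this to the pair $(\alpha^k,1)$. ∎

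**Proof of Corollary D.** Assume condition 2. If $\hat\beta$ is a knot, then (1) and (5) give
$$|f(\beta)|\le\tfrac A2\|\Sigma_\beta\|_\infty\le A\,g_{\rm top}(\hat\beta)+A(n-1).$$

Now assume condition 1. The difference $f(\beta)-f(\beta\sigma_{M(\beta)})$ is bounded. So Theorem B gives a constant $C'$ such that
$$|f(\beta)|\le\tfrac A2\|\Sigma_\beta\|_\infty+C'\qquad\text{for all }\beta\in B_n .$$
Apply this to $\beta=\beta_1^{kc_1}\cdots\beta_r^{kc_r}$ with $c_i\in\mathbb Z$. Dividing by $k$ and letting $k\to\infty$ gives
$$\Big|\sum_i c_if(\beta_i)\Big|\le\frac A2\,\Big\|\sum_i c_i\Sigma_{\beta_i}\Big\|_\infty .$$
By scaling and continuity, this holds for all real $c_i$.

Hence $\Sigma_\beta\mapsto f(\beta)$ defines a linear functional of norm at most $A/2$ on the span of the $\Sigma_\beta$ in $C(S^1)$. The Hahn–Banach and Riesz representation theorems provide $\mu$. ∎

**Proof of Corollary E.** First work in $B_3$. Let $\gamma'$ be the mirror braid, obtained by replacing each $\sigma_i$ in $\gamma$ by $\sigma_i^{-1}$. The knot $K_{(\gamma')^k}$ differs from the mirror image of $K_{\gamma^k}$ by at most four saddles. So $\Sigma_{\gamma'}=-\Sigma_\gamma$.

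Conjugation by the half twist exchanges $\sigma_1$ and $\sigma_2$. It takes $\gamma'$ to
$$\sigma_2^{-1}\sigma_1^2\sigma_2^{-3}\sigma_1\sigma_2^{-2}\sigma_1^3,$$
which is a cyclic rotation of $\gamma$. Therefore $\Sigma_\gamma=0$. By (5), $\hat\sigma(K_{\gamma^k})\le4$. Theorem C with $m=2$ now gives $g_{\rm top}(K_{\gamma^k})\le7$. The class $\Psi_n(\gamma^k)$ is the same for all $n\ge3$.

Next we find a homogeneous quasimorphism that is nonzero on $\gamma$. The quotient of $B_3$ by its centre is $\langle a,b\mid a^2,b^3\rangle$, with $\sigma_1\mapsto b^{-1}a$ and $\sigma_2^{-1}\mapsto ba$. For $k>0$, the image of $\gamma^k$ is a cyclically reduced word $\prod b^{\pm1}a$. Its runs of equal exponents have lengths $1,2,3,1,2,3,\dots$ in cyclic order. For the inverse word they are $3,2,1,3,2,1,\dots$. By the conjugacy theorem for free products, these two elements are not conjugate.

In a hyperbolic group, an element with no positive power conjugate to its inverse has positive stable commutator length [CF, Theorem A]. Bavard duality [Ba] therefore gives a homogeneous quasimorphism $f$ on $B_3$ with $f(\gamma)\ne0$.

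For a pure $n$-braid $\beta$, set
$$f_n(\beta)=\sum_{|I|=3}f(\beta_I),$$
where $\beta_I$ retains only the strands in $I$. This is a homogeneous quasimorphism on the pure braid group, invariant under conjugation by $B_n$. It extends to $B_n$. To see this, choose coset representatives $r$, including $1$. By invariance and finiteness of the index, $\beta r\mapsto f_n(\beta)$ is a quasimorphism, and its homogenization is the extension.

The braid $\gamma$ is pure. Its linking numbers $l_{ij}$ sum to zero, because its exponent sum is zero. Hence
$$f_n(\gamma)=f(\gamma)+(n-3)\sum_{i<j\le3}f(\sigma_1^{2l_{ij}})=f(\gamma)\neq0 .$$
So $\operatorname{scl}_{B_n}(\gamma)>0$. Since $\Sigma_\gamma=0$, the quasimorphism $f_n$ fails condition 2 of Corollary D for every $A$, and therefore fails condition 1. ∎

**Proof of Corollary F.** The unknot is trivial to check. A nontrivial torus knot has $\hat\sigma>0$, so Theorem C with $m=1$ gives the first assertion.

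For generic $u\in(0,1)$, the signature of $T_{p,q}$ at $e^{2\pi iu}$ is a signed count of the pairs $(a,b)$ with $0<a<p$ and $0<b<q$ [Lit]. A pair counts as $-1$ if $u<a/p+b/q<1+u$, and as $+1$ otherwise. This strip has area $\frac12+u(1-u)$ in the unit square. So the signature equals $-2u(1-u)pq+O(p+q)$, uniformly in $u$. Hence
$$\hat\sigma(T_{p,q})=\tfrac12pq+O(p+q),\qquad g_{\rm top}(T_{p,q})=\tfrac14pq+O(p+q). \tag{6}$$
Since $g_4(T_{p,q})=(p-1)(q-1)/2$ by [KM], the ratio tends to $\frac12$. ∎

**Sharpness.** By (6), $\|\Sigma_{\delta_n}\|_\infty=n/2+O(1)$, while $\Psi_n(\delta_n)=0$. So the error in Theorem B cannot be smaller than $n/4-O(1)$. The powers of $\delta_n$ also show that, for large $n$, Theorem B is false with $g_4$ in place of $g_{\rm top}$. We do not claim that the numerical constants in Theorems B and C are optimal.
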